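\documentclass[oneside,leqno]{amsart}
\usepackage{amssymb,amsmath,tabularx}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\supp}{\operatorname{supp}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\begin{document}

\title{On critical Mandelbrot cascades over non-amenable graphs}
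\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a transitive, finite range transition kernel with spectral radius less than one, for instance the simple random walk on a non-amenable group. Multiply the columns of $p$ by i.i.d.\ positive weights of mean one. Products of independent copies of this infinite matrix define a Mandelbrot cascade $Y_n$. It is the partition function of a directed polymer, and it drives the discrete time version of the Holley--Liggett smoothing process. We show that the critical theory of cascades on trees holds for all these systems, although they have no branching property. At the critical point the entropy of the cascade converges a.s.\ to a positive limit $D$ with a tail of order $1/r$, and $\sqrt n\,Y_n$ converges in probability to an explicit multiple of $D$. All spatially invariant fixed points of the critical smoothing transform are obtained from $D$, with no moment or mixing assumption. The subcritical limit of $Y_n$ vanishes linearly at the critical point, with slope proportional to $D$.
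\end{abstract}

\maketitle

\section{Introduction}

\subsection{The smoothing transform on a graph}
Let $V$ be a countable set, $o\in V$, and let $p$ be a transition kernel on $V$. Let $\omega_n(y)$, $n\ge1$, $y\in V$, be independent copies of a real random variable $\omega$, and put $\lambda(\beta)=\log\E e^{\beta\omega}$. For $\beta\ge0$ the formulas
\[
\xi_n(y)=e^{\beta\omega_n(y)-\lambda(\beta)},\qquad A_n(x,y)=p(x,y)\,\xi_n(y)
\]
define i.i.d.\ nonnegative matrices $A_n$ with mean $p$. Given a nonnegative random field $U=(U(x))_{x\in V}$ independent of $A_1$, set
\begin{equation}\label{smoothing}
\wh U(x)=\sum_{y\in V}A_1(x,y)\,U(y).
\end{equation}
The map $T$ which sends the law of $U$ to the law of $\wh U$ is the smoothing transform. Iterating it from the constant field leads to the Mandelbrot cascade
\begin{equation}\label{cascade}
W_n(y)=(A_1\cdots A_n)(o,y),\qquad Y_n=\sum_{y\in V}W_n(y).
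\end{equation}
The positive martingale $Y_n$ has a limit $Y=Y(\beta)$, and the critical point is
\[
\beta_c=\sup\{\beta\ge0:\ Y(\beta)>0\text{ a.s.}\}.
\]

The transformation $T$ is the version with simultaneous updates of the generalized smoothing process of Holley and Liggett \cite{HL}. The variable $Y_n$ is the normalized partition function of a directed polymer \cite{C}. The classical smoothing transform of Durrett and Liggett \cite{DL} is the mean field approximation in which the terms of \eqref{smoothing} are independent. This is the case when $p$ only moves away from the root of a tree.

In that case the theory is very complete. Kahane and Peyri\`ere \cite{KP} found $\beta_c$ and proved $Y(\beta_c)=0$, and Guivarc'h \cite{G} determined the power tail of $Y$ for $\beta<\beta_c$. At $\beta_c$, the so-called boundary case, there is a fixed point of infinite mean. It is unique up to scaling and is the limit of the derivative martingale \cite{DL,BK1,BK2,ABM}. A\"id\'ekon and Shi \cite{AS} proved that it is also the limit of $\sqrt n\,Y_n$, up to a constant; see \cite{BM} for a second proof and \cite{DRSV} for Gaussian chaos. Madaule \cite{M} obtained it as the limit of $Y(\beta)/(\beta_c-\beta)$.

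Buraczewski, Damek, Guivarc'h and Mentemeier \cite{BDGM} extended the subcritical theory to matrices preserving a finite dimensional cone. The boundary case for nonnegative matrices was then treated by Kolesko and Mentemeier \cite{KM} and by Grama, Mentemeier and Xiao \cite{GMX}. These papers use the independence of subtrees and the spectral theory of a transfer operator on a compact section of the cone.

Neither tool is available for the system \eqref{smoothing} itself, since paths which have separated meet again and the cone has infinite dimension. The mean field predictions can in fact be wrong. On $\Z^d$, $d\ge3$, Junk and Lacoin \cite{JL} proved that $Y(\beta_c)>0$, and Lacoin \cite{La} showed that the transition is of infinite order. Polymers on general graphs were studied by Cosco, Seroussi and Zeitouni \cite{CSZ}, mainly with regard to the existence of the different phases.

We prove that the critical theory described above holds on \emph{every} non-amenable transitive graph. No hyperbolicity, unimodularity or smallness of the spectral radius is assumed. To our knowledge the results are new even for the simple random walk on a regular tree.

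\subsection{Ad-hoc version of the main result}
The place of the derivative martingale is taken by the entropy
\begin{equation}\label{Dn}
D_n=-\sum_{y\in V}W_n(y)\log W_n(y).
\end{equation}
It is not a martingale, because entropy is lost whenever two paths merge.

\begin{thm}\label{thm:adhoc}
Let $p$ be the simple random walk on a connected, locally finite, non-amenable, vertex-transitive graph, and let $\omega$ be Gaussian. Then $0<\beta_c<\infty$. At $\beta=\beta_c$ the sequence $D_n$ converges a.s.\ to a limit $D\in(0,\infty)$, and there are constants $c_1,c_2>0$ such that, in probability,
\[
\lim_{n\to\infty}\sqrt n\;Y_n(\beta_c)=c_1D,\qquad \lim_{\beta\uparrow\beta_c}\frac{Y(\beta)}{\beta_c-\beta}=c_2D .
\]
Let $D(x)$ be the limit obtained with $x$ in place of $o$. If the graph is not bipartite, the automorphism invariant fixed points of $T$ at $\beta_c$ are exactly the laws of the fields $(R\,D(x))_{x\in V}$, where $R\ge0$ is an independent random variable.
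\end{thm}

The general statements allow non-symmetric kernels, which gives the following link with matrix cascades.

\begin{ex}\label{ex}
Let $F_N$ be the free group with generators $a_1,\dots,a_N$, $N\ge2$. Let $q$ be the kernel of a finitely supported random walk on an arbitrary countable group $G$. On $V=F_N\times G$ put $p((u,g),(ua_i,g'))=q(g,g')/N$. Then $Y_n$ is a sum of matrix products along the branches of the $N$-ary tree, each edge carrying an independent copy of the $G\times G$ matrix $N^{-1}q\,\mathrm{diag}(\xi)$. For trivial $G$ this is the cascade of \cite{KP}, and for finite $G$ it is a cascade of the type considered in \cite{BDGM}. For $G=\Z^d$ the matrices act on an infinite dimensional cone and none of their products is strictly positive. Our results apply to every $G$.
\end{ex}

\section{Statement of main results and notation}

\subsection{Notation and hypotheses}

\subsubsection{Geometric assumptions}
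A group $\Gamma$ acts transitively on $V$ and preserves $p$, and $p(o,\cdot)$ has finite support. We assume non-amenability in the following form: there are $C<\infty$ and $\rho\in(0,1)$ such that
\begin{equation}\tag{$\Nc$}
\|p^n\|_{\ell^2(V)\to\ell^2(V)}\le C\rho^n\qquad\text{for all }n\ge1 .
\end{equation}
This holds for the simple random walk on a non-amenable transitive graph \cite{K}, \cite[Section 10]{W}. It also holds for every random walk on a group whose steps generate a non-amenable subgroup \cite{DG}, hence in Example \ref{ex}.

Let $\Co$ be the cone of nonzero, nonnegative, finitely supported row vectors indexed by $V$. For $\eta\in\Co$ we write
\[
|\eta|=\sum_x\eta(x),\qquad \Hc(\eta)=-\sum_x\eta(x)\log\eta(x),\qquad \eta_n=\eta A_1\cdots A_n .
\]
Such sums always run over the support of the vector. Let $\F_n=\sigma(\omega_1,\dots,\omega_n)$.

\subsubsection{Moment assumptions}
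We assume that $\omega$ is not constant, that $\lambda$ is finite on $\R$, and that $\beta_c<\infty$. The last condition holds whenever $\omega$ is unbounded above (Lemma \ref{lem:alpha}). For $s\ge1$ define
\[
\kappa(s)=\lim_{n\to\infty}\Big(\E\sum_yW_n(y)^s\Big)^{1/n},\qquad
\alpha(\beta)=\lim_{n\to\infty}\frac1n\,\E\sum_yW_n(y)\log W_n(y).
\]
Both limits exist by superadditivity. We will see that $\alpha(\beta_c)=0$, that $\alpha'(\beta_c)$ exists and is positive, and that at $\beta=\beta_c$
\begin{equation}\label{sigma}
\sigma^2:=\lim_{n\to\infty}\frac1n\,\E\sum_yW_n(y)\log^2W_n(y)\in(0,\infty).
\end{equation}
All the hypotheses of this subsection are in force throughout the paper.

\subsection{Statement of main results}

\begin{thm}\label{thm:D}
Let $\beta=\beta_c$. Then almost surely $Y_n\to0$ and $D_n\to D$, where $0<D<\infty$. There are $c,C>0$ such that for all $r\ge1$
\[
\big|\E[D\wedge r]-\log r\big|\le C,\qquad \frac cr\le\P[D>r]\le\frac Cr .
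\]
\end{thm}

The next theorem is our main result. Its first part is the analogue of \cite{AS}.

\begin{thm}\label{thm:SH}
Let $\beta=\beta_c$. Then
\begin{equation}\label{SH}
\sqrt n\;Y_n\longrightarrow\sqrt{\frac2{\pi\sigma^2}}\;D\qquad\text{in probability.}
\end{equation}
Moreover, for every bounded continuous function $\varphi$, in probability,
\begin{equation}\label{rayleigh}
\sum_y\frac{W_n(y)}{Y_n}\,\varphi\Big(\frac{-\log W_n(y)}{\sigma\sqrt n}\Big)\longrightarrow\int_0^\infty\varphi(v)\,v\,e^{-v^2/2}\,dv .
\end{equation}
\end{thm}

By Theorem \ref{thm:D} we may define, at $\beta_c$,
\[
D^{(k)}(x)=\lim_{n\to\infty}\Hc(\delta_xA_{k+1}\cdots A_n),\qquad D(x)=D^{(0)}(x).
\]

\begin{thm}\label{thm:fix}
Let $\beta=\beta_c$. The law of $(D(x))_{x\in V}$ is a $\Gamma$-invariant fixed point of $T$. Conversely, every $\Gamma$-invariant fixed point of $T$ on $[0,\infty)^V$ is the law of $(R(x)D(x))_{x\in V}$ for a field $R$ independent of $(D(x))_{x\in V}$. This field satisfies $R(x)=R(x')$ whenever $p^n(x,y)\,p^n(x',y)>0$ for some $n$ and $y$.

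In particular, if $p$ is irreducible and aperiodic, the $\Gamma$-invariant fixed points are exactly the scale mixtures of the law of $(D(x))_{x\in V}$.
\end{thm}

In the last theorem all values of $\beta$ are coupled through the variables $\omega_n(y)$.

\begin{thm}\label{thm:near}
For $\beta<\beta_c$ close enough to $\beta_c$, the equation $\kappa(\chi)=1$ has a unique solution $\chi=\chi(\beta)>1$, and for $s>1$ we have $\E Y^s<\infty$ if and only if $s<\chi$. As $\beta\uparrow\beta_c$,
\[
\chi(\beta)-1\sim\frac{2\alpha'(\beta_c)}{\sigma^2}\,(\beta_c-\beta)\qquad\text{and}\qquad\frac{Y(\beta)}{\chi(\beta)-1}\longrightarrow D\quad\text{in probability.}
\]
\end{thm}

Theorem \ref{thm:adhoc} is a special case of these four theorems.

\begin{rem}
(1) By \eqref{SH}, the critical smoothing process started from a constant and multiplied by $\sqrt n$ converges in law to a multiple of the field $(D(x))_{x \in V}$.

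(2) The critical polymer measures converge. The weight which the polymer of length $n$ gives to an initial segment $o=x_0,\dots,x_k$ tends in probability to
\[
\prod_{i=1}^kA_i(x_{i-1},x_i)\;\frac{D^{(k)}(x_k)}{D}.
\]
The Shannon entropy of the endpoint law $W_n/Y_n$ equals $D_n/Y_n+\log Y_n$. It is therefore equivalent in probability to $\sigma\sqrt{\pi n/2}$.

(3) We have not tried to weaken the moment assumptions, and the tail of $D$ is found only up to constants. On these two points more is known for branching random walks.
\end{rem}

\subsection{The structure of the paper}
Section \ref{sec:change} introduces the usual size-biased measure and states the key estimate, Proposition \ref{prop:key}, which is proved in Section \ref{sec:key}. It says that the merging of paths costs only a bounded factor, on average, whatever the initial vector. As a result $\sum_x\eta(x)^s$ is an eigenfunction of all powers of the transfer operator up to a factor $1+O(s-1)$. This replaces the exact eigenfunction of \cite{BDGM}. A central limit theorem follows in Section \ref{sec:clt}.

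In Section \ref{sec:fluct} the independence of subtrees is replaced by a variance bound for functionals $\sum_yf(W_n(y))$. We apply this bound three times. The choice $f(w)=-w\log w$ gives Theorem \ref{thm:D} in Section \ref{sec:D}. An odd function of $\log w$, multiplied by $w$, gives Theorem \ref{thm:SH} in Section \ref{sec:SH}, with no need for walks conditioned to stay positive. The choice $f(w)=(w-w^\chi)/(\chi-1)$ gives Theorem \ref{thm:near} in Section \ref{sec:near}. Theorem \ref{thm:fix} is deduced from \eqref{SH} in Section \ref{sec:fix}. The appendix lists the main symbols.

\section{Change of measure}\label{sec:change}

We use the spine construction, which goes back to \cite{KP,Ly} for trees and was applied to polymers by Birkner \cite{B}. Under $\Q_x$, the spine $(X_n)_{n\ge0}$ is a Markov chain with kernel $p$ started at $x$. Given the spine, the $\omega_n(y)$ are independent. They have their original law if $y\ne X_n$, and this law tilted by $e^{\beta\omega-\lambda(\beta)}$ if $y=X_n$. We write $\Q_x$ also for the expectation, and $\Q=\Q_o$. Put
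\[
Z(m,n)=(A_{m+1}\cdots A_n)(X_m,X_n),\qquad S_n=\log Z(0,n),\qquad Z_n^\eta=\eta_n(X_n),
\]
with $Z(n,n)=1$. Expanding the matrix product into paths, we get for nonnegative $g$ and nonnegative $\F_n$-measurable $F$
\begin{equation}\label{m2o}
\E\Big[F\sum_y\eta_n(y)\,g(\eta_n(y))\Big]=\sum_x\eta(x)\,\Q_x\big[F\,g(Z^\eta_n)\big].
\end{equation}
The same expansion applies to functions of the whole path and of $\omega_1,\dots,\omega_n$.

Let $\G_m=\sigma(X_i,\omega_i:i\le m)$. Given $\G_m$, the process after time $m$ has law $\Q_{X_m}$. By transitivity, the array
\[
\big(Z(m+i,m+j),\,\omega_{m+j}(X_{m+j})\big)_{0\le i<j}
\]
is independent of $\G_m$, and its law depends neither on $m$ nor on the starting point. Furthermore, for $l\le m\le n$,
\begin{equation}\label{super}
Z(l,n)\ge Z(l,m)Z(m,n),\qquad Z^\eta_n\ge Z_m^\eta\,Z(m,n).
\end{equation}
Hence $\alpha=\lim\Q S_n/n$, and $S_n/n\to\alpha$ $\Q$-a.s.\ by Kingman's subadditive ergodic theorem. Set
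\[
u_n(t)=\Q\big[Z(0,n)^t\big]=\E\sum_yW_n(y)^{1+t}.
\]
This sequence is supermultiplicative for $t\ge0$ and submultiplicative for $t\le0$. We have $u_n(1)\le(\E\xi_1(o)^2)^n$ and $u_n(-1)\le(\#\supp p(o,\cdot))^n$. By Jensen's inequality,
\begin{equation}\label{crude}
u_n(t)\le e^{C|t|n}\qquad(|t|\le1),
\end{equation}
locally uniformly in $\beta$.

\begin{lem}\label{lem:alpha}
Either $Y=0$ a.s., or $Y>0$ a.s.\ and $(Y_n)$ is uniformly integrable. The first case holds if $\alpha>0$ and the second if $\alpha<0$. The function $\alpha$ is continuous and nondecreasing, and $\alpha(0)<0$. Consequently $\beta_c>0$, and $\alpha(\beta_c)=0$ if $\beta_c<\infty$. If $\omega$ is unbounded above, then $\beta_c<\infty$.
\end{lem}

\begin{proof}
{\sc Step 1.} We have $Y=\sum_xW_k(x)Y^{(k)}(x)$, where each $Y^{(k)}(x)$ has the law of $Y$ and depends only on $\omega_{k+1},\omega_{k+2},\dots$. The support of $W_k$ is deterministic, so $\{Y=0\}$ is a tail event. Also $\E[Y|\F_k]=Y_k\,\E Y$, so $(Y_n)$ is uniformly integrable if $\E Y>0$.

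Note that $\E[Y_n;Y_n>r]=\Q[Y_n>r]$. If $\alpha>0$, then $Y_n\ge Z(0,n)\to\infty$ $\Q$-a.s., so $Y=0$. Let $\alpha<0$. Splitting paths at their last contact with the spine gives $Y_n=\sum_{j\le n}Z(0,j)R_{j,n}$, where $R_{j,n}$ is the weight of the paths from $(j,X_j)$ which avoid the spine during $(j,n]$. Since $\Q R_{j,n}\le1$, we have $R_{j,n}\le r(j+1)^2$ for all $j\le n$ with $\Q$-probability at least $1-2/r$. Moreover $\sum_j(j+1)^2Z(0,j)<\infty$ $\Q$-a.s. Thus $(Y_n)$ is tight under $\Q$, that is, uniformly integrable under $\P$.

{\sc Step 2.} Let $\Omega_n=\sum_{i\le n}\omega_i(X_i)$. Its terms are i.i.d.\ with mean $\lambda'(\beta)$ and variance $\lambda''(\beta)$. Differentiation of $\E\sum_yW_n(y)\log W_n(y)$ gives
\begin{equation}\label{deriv}
\frac d{d\beta}\Q S_n=\E\sum_y\frac{dW_n(y)}{d\beta}\log W_n(y)=\Cov_\Q(\Omega_n,S_n).
\end{equation}
Fix the spine and all weights except $v=\omega_i(X_i)$. Then $S_n$ is a convex function of $v$ with derivative $\beta q_i$, where
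\[
q_i=Z(0,i)Z(i,n)/Z(0,n)\in(0,1].
\]
If $v'$ is an independent copy of $v$, then $\Cov_\Q(v,S_n)=\Q[(v'-v)^+(S_n(v')-S_n(v))]$. Therefore
\begin{equation}\label{cov}
\beta\,\Q\big[((v'-v)^+)^2q_i\big]\le\Cov_\Q(\omega_i(X_i),S_n)\le\beta\lambda''(\beta).
\end{equation}
So $\alpha$ is nondecreasing and locally Lipschitz. By ($\Nc$), $p^n(o,y)\le C\rho^n$, whence $\alpha(0)\le\log\rho$. Finally
\[
\alpha\ge\Q S_1=\beta\lambda'(\beta)-\lambda(\beta)+\sum_yp(o,y)\log p(o,y),
\]
which tends to infinity with $\beta$ if $\omega$ is unbounded above.
\end{proof}

For $\eta\in\Co$ and $x\in\supp\eta$, define under $\Q_x$ the defect $\Delta_n^\eta\ge0$ by
\begin{equation}\label{defect}
\log Z_n^\eta=\log\eta(x)+S_n+\Delta_n^\eta .
\end{equation}
It measures the mass which reaches the spine from starting points other than $x$.

\begin{prop}\label{prop:key}
There are a compact interval $J\subset(0,\infty)$ with $\beta_c$ in its interior, $\theta\in(0,\frac14]$ and $C<\infty$ with the following property. For every $\eta\in\Co$ there is a function $b_\eta\ge1$ on $\supp\eta$ such that for all $\beta\in J$, $0\le t\le\theta$ and $n\ge0$,
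\begin{align}
\Q_x\big[Z(0,n)^t\,e^{\theta\Delta_n^\eta}\big]&\le u_n(t)\,b_\eta(x),\label{key1}\\
\sum_x\eta(x)^{1+t}\,b_\eta(x)&\le C\sum_x\eta(x)^{1+t}.\label{key2}
\end{align}
\end{prop}

From now on $\beta\in J$. The constants $c,C>0$ may change from line to line. They do not depend on $\beta$, on $\eta$ or on time.

\section{Merging of paths -- proof of Proposition \ref{prop:key}}\label{sec:key}

The idea is that near $\beta_c$ the mass on the spine decays at a very small exponential rate, if at all. By ($\Nc$), the mass which has avoided the spine for a long time is diluted much faster.

\begin{proof}[Proof of Proposition \ref{prop:key}]
{\sc Step 1, choice of $\theta$ and $J$.} Since $\alpha(\beta_c)=0$, there is $m$ such that $u_m'(0)=\Q S_m>m\log\rho$ at $\beta_c$. Hence $u_m(-2\theta)<\rho^{-2\theta m}$ for some $\theta\in(0,\frac14]$. By continuity this remains true for $\beta$ in an interval $J$ around $\beta_c$. Submultiplicativity and Jensen's inequality give
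\begin{equation}\label{neg}
u_j(-s)\le C\rho^{-sj}\qquad(0\le s\le2\theta,\ j\ge0).
\end{equation}
Since $u_j(t)u_j(-t)\ge1$ and $u_n(t)\ge u_j(t)u_{n-j}(t)$, it follows that
\begin{equation}\label{ratio}
u_{n-j}(t)\le C\rho^{-tj}u_n(t)\qquad(0\le t\le\theta,\ j\le n).
\end{equation}

{\sc Step 2, first contact.} For $j\ge1$ let $K_j$ be the sum of $\eta(x_0)\prod_{i\le j}A_i(x_{i-1},x_i)$ over the paths with $x_i\ne X_i$ for $0\le i<j$ and $x_j=X_j$. Then $K_j$ is $\G_j$-measurable and
\[
Z_n^\eta=\eta(x)Z(0,n)+\sum_{j=1}^nK_j\,Z(j,n).
\]
Only the last weight of a path in $K_j$ is tilted, so $\Q_x[K_j\,|\,X]\le C\,(\eta p^j)(X_j)$. Therefore
\begin{equation}\label{rj}
\Q_x\Big[\Big(\frac{K_j}{\eta(x)}\Big)^{1/2}\Big]\le C\,r_j(x),\qquad r_j(x):=\frac{\big(p^j\sqrt{\eta p^j}\,\big)(x)}{\sqrt{\eta(x)}} .
\end{equation}
We use subadditivity of $w\mapsto w^\theta$, and then \eqref{super} together with $t-\theta\le0$:
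\[
Z(0,n)^te^{\theta\Delta^\eta_n}=Z(0,n)^{t-\theta}\Big(\frac{Z_n^\eta}{\eta(x)}\Big)^\theta
\le Z(0,n)^t+\sum_{j=1}^n\Big(\frac{K_j}{\eta(x)}\Big)^{\theta}Z(0,j)^{t-\theta}\,Z(j,n)^t .
\]
The factor $Z(j,n)^t$ is independent of $\G_j$. Apply the Cauchy--Schwarz inequality to the other two factors, and recall that $2\theta\le\frac12$. By \eqref{neg}, \eqref{ratio} and \eqref{rj}, the expectation of the $j$th term is at most
\[
C\,r_j(x)^{2\theta}\,u_j(2t-2\theta)^{1/2}\,u_{n-j}(t)\le C_0\,r_j(x)^{2\theta}\rho^{-\theta j}\,u_n(t).
\]
This proves \eqref{key1} with
\[
b_\eta(x)=1+C_0\sum_{j\ge1}\rho^{-\theta j}\,r_j(x)^{2\theta}.
\]

{\sc Step 3, averaging.} Let $s=1+t$. The operator $p^j$ has norm at most $C\rho^j$ on $\ell^2$ and norm one on $\ell^\infty$. By the Riesz--Thorin theorem its norm on $\ell^{2s}$ is at most $(C\rho^j)^{1/s}$. Interpolating the action on row vectors between $\ell^1$ and $\ell^2$, we also get
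\begin{equation}\label{lq}
\|\eta p^j\|_q\le C\|\eta\|_q\qquad(1\le q\le2).
\end{equation}
Hence
\[
\sum_x\eta(x)^s\,r_j(x)^{2s}\le\big\|p^j\sqrt{\eta p^j}\,\big\|_{2s}^{2s}\le C\rho^{2j}\|\eta p^j\|_s^s\le C\rho^{2j}\sum_x\eta(x)^s .
\]
By Jensen's inequality, the average of $r_j^{2\theta}$ with respect to the weights $\eta(x)^s$ is at most $C\rho^{2\theta j/s}$. Since $2/s\ge8/5$, summation over $j$ gives \eqref{key2}.
\end{proof}

We collect the consequences that will be used. Put
\[
\ell(\eta,x)=1+|\log\eta(x)|+\log\frac{|\eta|}{\eta(x)},\qquad
\Delta(m,n)=\log\frac{Z(0,m+n)}{Z(0,m)Z(m,m+n)}\ge0 .
\]

\begin{cor}\label{cor}
For all $\eta\in\Co$, $m,n\ge0$ and $0\le t\le\theta$:
\begin{enumerate}
\item $\sum_x\eta(x)\,\Q_x[e^{\theta\Delta_n^\eta}]\le C|\eta|$, \ $\Q_x[\Delta^\eta_n]\le C\ell(\eta,x)$ \ and \ $\Q[e^{\theta\Delta(m,n)}]\le C$;
\item $\displaystyle e^{-Ct}\kappa(1+t)^n\sum_x\eta(x)^{1+t}\le\E\sum_y\eta_n(y)^{1+t}\le e^{Ct}\kappa(1+t)^n\sum_x\eta(x)^{1+t}$;
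\item $\big|\log\Q_x[(Z_n^\eta)^t]-n\log\kappa(1+t)\big|\le Ct\,\ell(\eta,x)$.
\end{enumerate}
\end{cor}

\begin{proof}
The first bound in (1) is the case $t=0$ of the proposition. That case also gives $b_\eta(x)\le C|\eta|/\eta(x)$, and the second bound follows by Jensen's inequality. Given $\G_m$, the variable $\Delta(m,n)$ is distributed as $\Delta^\eta_n$ under $\Q_x$ with $\eta=W_m$ and $x=X_m$. Thus $\Q[e^{\theta\Delta(m,n)}]\le\E\sum_xW_m(x)b_{W_m}(x)\le C$.

Next, \eqref{key1} and Jensen's inequality for the probability $Z(0,n)^t\,\Q_x/u_n(t)$ give
\begin{equation}\label{sandwich}
\eta(x)^tu_n(t)\le\Q_x[(Z^\eta_n)^t]\le\eta(x)^tu_n(t)\,b_\eta(x)^{t/\theta}.
\end{equation}
Multiply by $\eta(x)$ and sum. By \eqref{m2o}, \eqref{key2} and Jensen's inequality,
\[
u_n(t)\sum_x\eta(x)^{1+t}\le\E\sum_y\eta_n(y)^{1+t}\le e^{Ct}u_n(t)\sum_x\eta(x)^{1+t}.
\]
With $\eta=W_m$ this yields $u_mu_n\le u_{m+n}\le e^{Ct}u_mu_n$. Hence
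\[
e^{-Ct}\kappa(1+t)^n\le u_n(t)\le\kappa(1+t)^n .
\]
Now (2) follows, and (3) follows from \eqref{sandwich}.
\end{proof}

\section{Central limit theorem}\label{sec:clt}

Write $\ov S_n=S_n-\Q S_n$. Norms and variances in this section refer to $\Q$.

\begin{prop}\label{prop:clt}
For $\beta\in J$ and $n\ge1$,
\begin{equation}\label{moments}
|\Q S_n-n\alpha|\le C,\qquad c\sqrt n\le\|\ov S_n\|_2\le\|\ov S_n\|_6\le C\sqrt n .
\end{equation}
There is a continuous positive function $\sigma(\beta)$ on $J$ such that $\big|\,\|\ov S_n\|_2-\sigma(\beta)\sqrt n\,\big|\le C$, and $\ov S_n/(\sigma(\beta)\sqrt n)$ converges in law to a standard Gaussian variable. The function $\alpha$ is of class $C^1$ on $J$, with $\alpha'>0$. Finally, uniformly in $\beta\in J$,
\begin{equation}\label{expansion}
\log\kappa(1+t)=\alpha t+\tfrac12\sigma(\beta)^2t^2+o(t^2)\qquad(t\downarrow0).
\end{equation}
\end{prop}

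In particular \eqref{sigma} holds with $\sigma=\sigma(\beta_c)$.

\begin{proof}
{\sc Step 1.} By Corollary \ref{cor}(1), $0\le\Q S_{m+n}-\Q S_m-\Q S_n\le C$. This gives the first bound in \eqref{moments}.

Cut $[0,n]$ into $K$ consecutive blocks. Split the list of blocks into two halves, split each half again, and continue until single blocks remain. Each split creates a defect distributed as some $\Delta(m,m')$. The variable $S_n$ is the sum of all these defects and of the values of $\log Z$ on the $K$ blocks. Round $l=0,1,\dots$ creates at most $2^l$ defects, and they are independent. By the Marcinkiewicz--Zygmund inequality, their centered sum has $L^6$ norm at most $C2^{l/2}$. So the centered sum of all defects has $L^6$ norm at most $C\sqrt K$.

With blocks of length one we get $\|\ov S_n\|_6\le C\sqrt n$. For $n=kL+r$ with $0\le r<L$, we then get
\begin{equation}\label{blocks}
S_n=\sum_{i=1}^k\log Z((i-1)L,iL)+R,\qquad\|R-\Q R\|_2\le C(\sqrt k+\sqrt L),
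\end{equation}
where the $k$ terms are i.i.d. Letting $n\to\infty$ with $L$ fixed shows
\[
\limsup_{n\to\infty}\Big|\frac{\|\ov S_n\|_2}{\sqrt n}-\frac{\|\ov S_L\|_2}{\sqrt L}\Big|\le\frac C{\sqrt L},\qquad
\limsup_{n\to\infty}\Big|\frac{\Cov(\Omega_n,S_n)}n-\frac{\Cov(\Omega_L,S_L)}L\Big|\le\frac C{\sqrt L}.
\]
Thus both sequences converge uniformly on $J$, with error at most $C/\sqrt L$ at index $L$. The first limit is a continuous function $\sigma(\beta)$. By \eqref{deriv}, the second is the continuous derivative of $\alpha$.

{\sc Step 2.} In \eqref{cov} we have $q_i=e^{-\Delta(i,n-i)}$, so $\Q[q_i<e^{-r}]\le Ce^{-\theta r}$. Also $\Q[v'-v>c]\ge c$, because $\omega$ is not constant. Hence $\Cov(\Omega_n,S_n)\ge cn$. This gives $\alpha'\ge c$ and, by the Cauchy--Schwarz inequality, $\|\ov S_n\|_2\ge c\sqrt n$. The central limit theorem follows from \eqref{blocks} and the i.i.d.\ case, on letting $n\to\infty$ and then $L\to\infty$.

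{\sc Step 3.} Fix $M\ge1$ and let $L=\lceil M/t\rceil$. By Corollary \ref{cor}(2) and \eqref{moments},
\[
\log\kappa(1+t)=\alpha t+L^{-1}\log\Q\big[e^{t\ov S_L}\big]+O(t/L).
\]
By \eqref{crude}, $\Q[e^{2t|\ov S_L|}]\le C_M$. Taylor's formula and \eqref{moments} now give
\[
\Q\big[e^{t\ov S_L}\big]=1+\tfrac12t^2\|\ov S_L\|_2^2+O_M(t^3L^{3/2})=1+\tfrac12\sigma(\beta)^2t^2L+O_M(t^{3/2}).
\]
So the error in \eqref{expansion} is $O(t^2/M)+O_M(t^{5/2})$, and $M$ is arbitrary.
\end{proof}

The function $\log\kappa$ is convex and vanishes at $1$. By \eqref{expansion}, there is $\beta_0<\beta_c$ in $J$ such that for $\beta_0\le\beta<\beta_c$ it has exactly one further zero $\chi=1+t_\beta$, with $t_\beta\le\theta$. As $\beta\uparrow\beta_c$,
\begin{equation}\label{tbeta}
t_\beta\sim\frac{2|\alpha(\beta)|}{\sigma^2}\sim\frac{2\alpha'(\beta_c)}{\sigma^2}(\beta_c-\beta),\qquad
\log\kappa(1+t_\beta/2)\sim-\frac{\sigma^2t_\beta^2}8 .
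\end{equation}
Below we move $\beta_0$ closer to $\beta_c$ when necessary.

\section{A variance estimate}\label{sec:fluct}

In this section $\beta_0\le\beta\le\beta_c$, and $\eta\in\Co$ satisfies $|\eta|\le1$. Let
\[
\tau=\inf\{j\ge0:\ |\eta_j|>1\}.
\]
Since $|\eta_j|$ is a positive martingale, $\P[\tau<\infty]\le|\eta|$.

\begin{lem}\label{lem:occ}
We have $\displaystyle\sum_{j\ge0}\E\Big[\1_{\{\tau>j\}}\sum_y\eta_j(y)^{3/2}\Big]\le C|\eta|$.
\end{lem}

\begin{proof}
Let $\tau'=\inf\{j:Z^\eta_j>1\}\ge\tau$. By \eqref{m2o} it suffices to bound
\begin{equation}\label{occ}
\sum_x\eta(x)\sum_{j\ge0}\Q_x\big[(Z_j^\eta)^{1/2};\ \tau'>j\big].
\end{equation}
By \eqref{moments} and the Paley--Zygmund inequality, $\Q[\ov S_k\ge c_0\sqrt k]\ge c_0$ for some $c_0>0$ and all $k\ge1$. Also $\Q S_k\ge-C-|\alpha|k$. Hence there is an integer $k_0$ such that
\[
\Q[S_{k_0l^2}>l]\ge c_0\qquad\text{for all integers }1\le l\le L:=\lfloor1/(k_0|\alpha|)\rfloor,
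\]
where $L=\infty$ at $\beta_c$. For such $l$, \eqref{super} and independence give
\[
c_0\,\Q_x[\tau'>j,\ Z^\eta_j\ge e^{-l}]\le\Q_x[j<\tau'\le j+k_0l^2].
\]
The sum over $j$ of the right-hand side is at most $k_0l^2$. So the part of \eqref{occ} on which $Z_j^\eta\ge e^{-L}$ is at most $|\eta|\sum_{l\ge1}e^{-(l-1)/2}k_0l^2/c_0\le C|\eta|$.

The other part occurs only if $\beta<\beta_c$. On it, $(Z_j^\eta)^{1/2}\le e^{-L/4}(Z_j^\eta)^{t_\beta/2}$. By Corollary \ref{cor}(2) and \eqref{tbeta}, it is at most
\[
Ce^{-L/4}|\eta|\sum_{j\ge0}\kappa(1+t_\beta/2)^j\le Ce^{-c/t_\beta}\,t_\beta^{-2}\,|\eta|\le C|\eta|.\qedhere
\]
\end{proof}

Let $f$ be continuous on $[0,\infty)$ and of class $C^1$ on $(0,\infty)$, with $f(0)=0$ and $f'(w)=O(w^{1/2}+w^{-1/2})$. For $\zeta\in\Co$ put $\Phi_k(\zeta)=\E\sum_yf(\zeta_k(y))$, and let $\Phi_k(0)=0$. For $x\in\supp\zeta$,
\begin{equation}\label{grad}
\frac{\partial\Phi_k}{\partial\zeta(x)}(\zeta)=\E\sum_y(A_1\cdots A_k)(x,y)\,f'(\zeta_k(y))=\Q_x\big[f'(Z_k^\zeta)\big].
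\end{equation}
For a fixed horizon $m$, consider the martingale
\[
M_j=\E\Big[\sum_yf(\eta_m(y))\,\Big|\,\F_j\Big]=\Phi_{m-j}(\eta_j),\qquad0\le j\le m .
\]

\begin{prop}\label{prop:var}
Suppose that, for some $\eps>0$,
\begin{equation}\label{hyp}
\big|\Q_x[f'(Z_k^\zeta)]\big|\le\eps\,e^{\ell(\zeta,x)/8}\qquad\text{for all }k\le m,\ \zeta\in\Co,\ x\in\supp\zeta .
\end{equation}
Then for $0\le n\le m$, with a constant $C$ which does not depend on $f$,
\[
\E\big[(M_{m\wedge\tau}-M_{n\wedge\tau})^2\big]\le C\eps^2\sum_{j\ge n}\E\Big[\1_{\{\tau>j\}}\sum_y\eta_j(y)^{3/2}\Big]\le C\eps^2|\eta| .
\]
\end{prop}

\begin{proof}
We use the Efron--Stein inequality \cite[Theorem 3.1]{BLM}. If $F$ is a square integrable function of finitely many independent variables, and $F_y$ does not depend on the $y$th variable, then $\Var F\le\sum_y\E(F-F_y)^2$.

Condition on $\F_j$ and assume $\tau>j$. The coordinates $\eta_{j+1}(y)=(\eta_jp)(y)\,\xi_{j+1}(y)$ are then independent. Let $F=M_{j+1}=\Phi_{m-j-1}(\eta_{j+1})$, and let $F_y$ be obtained by replacing the coordinate $\eta_{j+1}(y)$ with $0$. Distinguishing the cases $\zeta(y)\le1$ and $\zeta(y)>1$, one checks that
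\[
e^{\ell(\zeta,y)/8}\le2(1+|\zeta|)\,\zeta(y)^{-1/4}.
\]
Integration of \eqref{grad} in the $y$th coordinate gives
\[
|F-F_y|\le3\eps\,(1+|\eta_{j+1}|)\,\eta_{j+1}(y)^{3/4}.
\]
Since $|\eta_j|\le1$, Minkowski's inequality gives $\E[|\eta_{j+1}|^4\,|\,\F_j]\le C$. By the Cauchy--Schwarz inequality and \eqref{lq},
\[
\E\big[(M_{j+1}-M_j)^2\,\big|\,\F_j\big]\le C\eps^2\sum_y(\eta_jp)(y)^{3/2}\le C\eps^2\sum_y\eta_j(y)^{3/2}
\]
on $\{\tau>j\}$. Sum over $j$ and apply Lemma \ref{lem:occ}.
\end{proof}

\section{The critical cascade -- proof of Theorem \ref{thm:D}}\label{sec:D}

In Sections \ref{sec:D}--\ref{sec:fix} we take $\beta=\beta_c$. Then $|\Q S_n|\le C$, and $S_n/(\sigma\sqrt n)$ is asymptotically standard Gaussian.

\begin{proof}[Proof of Theorem \ref{thm:D}]
{\sc Step 1.} For every $r>0$ we have $\E[Y_n;Y_n>r]\ge\Q[S_n>\log r]\to\frac12$. So $(Y_n)$ is not uniformly integrable, and $Y=0$ by Lemma \ref{lem:alpha}.

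Take $f(w)=-w\log w$. By \eqref{m2o}, \eqref{defect} and Corollary \ref{cor}(1), for all $k$ and $\zeta\in\Co$,
\begin{equation}\label{PhiH}
|\Phi_k(\zeta)-\Hc(\zeta)|=\Big|\sum_x\zeta(x)\,\Q_x[S_k+\Delta_k^\zeta]\Big|\le C|\zeta| .
\end{equation}
In the same way $|\Q_x[f'(Z^\zeta_k)]|=|1+\Q_x[\log Z_k^\zeta]|\le C\ell(\zeta,x)$. Thus \eqref{hyp} holds with a constant $\eps$, for every horizon $m$.

{\sc Step 2, convergence.} Let $0<a\le1$ and $\eta=a\delta_o$. Then
\[
\eta_j=aW_j,\qquad\Hc(\eta_j)=aD_j-aY_j\log a,\qquad\{\tau=\infty\}=\{Y^*\le1/a\},
\]
where $Y^*=\sup_jY_j<\infty$. By \eqref{PhiH}, on $\{\tau=\infty\}$ we have
\[
a\max_{n\le j\le m}|D_j-D_n|\le\max_{n\le j\le m}|M_{j\wedge\tau}-M_{n\wedge\tau}|+C\sup_{j\ge n}Y_j .
\]
By Doob's inequality and Proposition \ref{prop:var}, the first term on the right tends to zero in $L^2$ as $n\to\infty$, uniformly in $m$. The second tends to zero a.s. Hence $\sup_{j\ge n}|D_j-D_n|\to0$ in probability on $\{Y^*\le1/a\}$. As $a$ is arbitrary, $D_n$ converges a.s.\ to a finite limit $D$. We have $D\ge0$, since $D_n\ge0$ whenever $Y_n\le1$.

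{\sc Step 3, the tail.} By \eqref{PhiH} and Proposition \ref{prop:var},
\begin{equation}\label{Mmom}
\E M_{m\wedge\tau}=M_0=a\log(1/a)+O(a),\qquad\E M^2_{m\wedge\tau}\le Ca .
\end{equation}
Since $\P[\tau\le m]\le a$, the Cauchy--Schwarz inequality gives $\E[M_{m\wedge\tau};\tau\le m]=O(a)$. The variables $M_m\1_{\{\tau>m\}}=\Hc(\eta_m)\1_{\{\tau>m\}}$ are bounded in $L^2$ and converge a.s.\ to $aD\1_{\{\tau=\infty\}}$. With $r=1/a$ we obtain
\[
\E[D;Y^*\le r]=\log r+O(1),\qquad\E[D^2;Y^*\le r]\le Cr,\qquad\P[Y^*>r]\le1/r .
\]
It follows that $\P[D>r]\le C/r$, and that
\[
\big|\E[D\wedge r]-\E[D;Y^*\le r]\big|\le r\,\P[Y^*>r]+r^{-1}\E[D^2;Y^*\le r]\le C .
\]
So $\E[D\wedge r]=\log r+O(1)$. For a large constant $K$ this gives
\[
Kr\,\P[D>r]\ge\E[D\wedge Kr]-\E[D\wedge r]\ge1 .
\]

{\sc Step 4, positivity.} For $\zeta=\zeta^1+\dots+\zeta^N$ with $\zeta^i\in\Co$, we have
\[
0\le\sum_i\Hc(\zeta^i)-\Hc(\zeta)\le|\zeta|\log N .
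\]
Apply this to $W_n=\sum_xW_k(x)\,\delta_xA_{k+1}\cdots A_n$ and let $n\to\infty$. All total masses tend to zero, so
\begin{equation}\label{Deq}
D=\sum_xW_k(x)\,D^{(k)}(x).
\end{equation}
Thus $\{D=0\}$ is a tail event. By Step 3 its probability is less than one, hence zero.
\end{proof}

We shall also need the normalized entropy
\[
\wh D_n=Y_n\,\Hc(W_n/Y_n)=D_n+Y_n\log Y_n\ge0,
\]
which converges a.s.\ to $D$. In the notation of the proof, $a\wh D_m\le\Hc(\eta_m)=M_m$ on $\{\tau>m\}$. By \eqref{Mmom}, $\P[\wh D_m>1/a]\le Ca$. Therefore
\begin{equation}\label{Dhalf}
\sup_m\E\big[\wh D_m^{1/2}\big]<\infty .
\end{equation}

\section{Proof of Theorem \ref{thm:SH}}\label{sec:SH}

\subsection{Sketch of the proof}
Under $\P$, sites with $\log W_n(y)$ positive and of order $\sqrt n$ are typically absent. So in a sum $\sum_yW_n(y)\,\varphi(-\log W_n(y)/\sigma\sqrt n)$ we are free to change $\varphi$ on the negative half-line, and we make it odd. By the symmetry of the Gaussian law, the gradient \eqref{grad} then becomes small. The sum is therefore close to its expectation, and this expectation is given by the heat kernel killed at zero. We apply this between the times $\delta N$ and $N$. To first order the killed kernel is linear in the starting point, and this produces the entropy.

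\subsection{A reflection principle}
Let $\mathsf g$ be a standard Gaussian variable with density $\gamma$. For bounded $\varphi$ put
\[
G\varphi(r)=\E\big[\operatorname{sgn}(r+\mathsf g)\,\varphi(|r+\mathsf g|)\big]=\int_0^\infty\varphi(v)\big(\gamma(v-r)-\gamma(v+r)\big)\,dv .
\]
Then $G\varphi(0)=0$, $|G\varphi|\le\|\varphi\|_\infty$, and the first two derivatives of $G\varphi$ are bounded. Hence
\begin{equation}\label{G}
G\varphi(r)=O(|r|),\qquad G\varphi(r)=c_\varphi r+O(r^2),\qquad c_\varphi=\sqrt{\frac2\pi}\int_0^\infty\varphi(v)\,v\,e^{-v^2/2}dv .
\end{equation}
For $\eta\in\Co$ with $|\eta|=1$ and for $m\ge1$, write
\[
r_x=\frac{-\log\eta(x)}{\sigma\sqrt m},\qquad I_m(\varphi)=\sum_y\eta_m(y)\,\varphi\Big(\frac{-\log\eta_m(y)}{\sigma\sqrt m}\Big).
\]

\begin{lem}\label{lem:refl}
Let $\varphi\in C^1(\R)$, with $\varphi$ and $\varphi'$ bounded. Then
\[
e_m:=I_m(\varphi)-\sum_x\eta(x)\,G\varphi(r_x)\qquad\text{satisfies}\qquad\lim_{m\to\infty}\ \sup_{|\eta|=1}\E|e_m|^{1/2}=0 .
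\]
\end{lem}

\begin{proof}
All limits in this proof are uniform in $\eta$. Recall that convergence in law implies uniform convergence of expectations over any family of functions which is uniformly bounded and uniformly Lipschitz.

{\sc Step 1, the mean.} Let $h$ be bounded and Lipschitz. By \eqref{m2o}, Corollary \ref{cor}(1) and the central limit theorem,
\begin{equation}\label{mean}
\E I_m(h)=\sum_x\eta(x)\,\Q_x\Big[h\Big(r_x-\frac{S_m+\Delta^\eta_m}{\sigma\sqrt m}\Big)\Big]=\sum_x\eta(x)\,\E h(r_x+\mathsf g)+o(1).
\end{equation}

{\sc Step 2, odd functions.} Let $h\in C^1(\R)$ be odd, with $h$ and $h'$ bounded. We claim that $I_m(h)-\E I_m(h)\to0$ in probability. Fix $a\in(0,1)$ and put
\[
f(w)=w\,h\Big(\frac{-\log(w/a)}{\sigma\sqrt m}\Big),\qquad\text{so that}\qquad\sum_yf(a\eta_m(y))=aI_m(h).
\]
By \eqref{defect} and Corollary \ref{cor}(1),
\[
\big|\Q_x[f'(Z_k^\zeta)]\big|\le\Big|\Q\Big[h\Big(\frac{S_k}{\sigma\sqrt m}\Big)\Big]\Big|+\frac{C_{a,h}\,\ell(\zeta,x)}{\sqrt m}.
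\]
The first term tends to zero as $m\to\infty$, uniformly in $k\le m$. For $k\le\sqrt m$ this follows from $h(0)=0$ and $\Q|S_k|\le C\sqrt k$. For $\sqrt m<k\le m$ it follows from the central limit theorem, because the functions $v\mapsto h(v\sqrt{k/m})$ are odd, uniformly bounded and uniformly Lipschitz.

So \eqref{hyp} holds with $\eps=\eps_m\to0$. Apply Proposition \ref{prop:var} to the initial vector $a\eta$. For every $\delta>0$,
\[
\P\big[|I_m(h)-\E I_m(h)|>\delta\big]\le\P[\tau<\infty]+\frac{C\eps_m^2a}{(a\delta)^2}\le a+o(1).
\]
Since $a$ is arbitrary, the claim follows.

{\sc Step 3.} Given $\delta>0$, choose $h$ as in Step 2 with $h=\varphi$ on $[\delta,\infty)$ and $|h|\le\|\varphi\|_\infty$. Then $|\E h(r+\mathsf g)-G\varphi(r)|\le2\|\varphi\|_\infty\delta$ for all $r$. Let $\psi$ be Lipschitz with $\1_{[-\delta,\delta]}\le\psi\le\1_{[-2\delta,2\delta]}$.

The event $\{|\eta_m|\le e^{\delta\sigma\sqrt m}\}$ has probability tending to one. On it, no argument of $\varphi$ in $I_m(\varphi)$ is below $-\delta$, and so
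\[
|I_m(\varphi)-I_m(h)|\le2\|\varphi\|_\infty I_m(\psi).
\]
By \eqref{mean}, $\E I_m(\psi)\le2\delta+o(1)$. Combining this with Steps 1 and 2 and letting $\delta\to0$, we find that $e_m\to0$ in probability. Since $\E|e_m|\le2\|\varphi\|_\infty$, the lemma follows.
\end{proof}

\subsection{Tightness}
Let $V_n=\sum_yW_n(y)\log^2W_n(y)$.

\begin{lem}\label{lem:tight}
The sequences $\sqrt n\,Y_n$ and $V_n/\sqrt n$ are tight.
\end{lem}

\begin{proof}
For $N\ge2$ put $n=\lfloor N/2\rfloor$ and $m=N-n$. Apply Lemma \ref{lem:refl} conditionally on $\F_n$, with $\eta=W_n/Y_n$ and $\varphi=1$. By \eqref{G},
\[
\sqrt N\,Y_N\le C\wh D_n+2\sqrt n\,Y_n\,|e_m| .
\]
Let $y_N=\E[(\sqrt N\,Y_N)^{1/2}]$. By \eqref{Dhalf} and Lemma \ref{lem:refl}, $y_N\le C+\frac12y_{\lfloor N/2\rfloor}$ for all large $N$. So $(y_N)$ is bounded.

Next use $(u+v)^2\le\frac54u^2+5v^2$ together with \eqref{m2o}, \eqref{moments} and Corollary \ref{cor}(1):
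\[
\E[V_N|\F_n]=\sum_xW_n(x)\,\Q_x\big[(\log W_n(x)+S_m+\Delta_m^{W_n})^2\big]\le\tfrac54V_n+CmY_n .
\]
Hence $v_N=\E[(V_N/\sqrt N)^{1/2}]$ satisfies $v_N\le\big(\frac5{4\sqrt2}\big)^{1/2}v_n+Cy_n$. Since $5<4\sqrt2$, the sequence $(v_N)$ is bounded too.
\end{proof}

\subsection{Proof}

\begin{proof}[Proof of Theorem \ref{thm:SH}]
Let $\varphi$ be as in Lemma \ref{lem:refl}. Fix $\delta\in(0,\frac12)$ and put $n=\lfloor\delta N\rfloor$, $m=N-n$. Apply the lemma conditionally on $\F_n$ with $\eta=W_n/Y_n$. By \eqref{G},
\begin{multline}\label{final}
\sqrt N\sum_yW_N(y)\,\varphi\Big(\frac{-\log(W_N(y)/Y_n)}{\sigma\sqrt m}\Big)\\
=\frac{c_\varphi}\sigma\sqrt{\frac Nm}\;\wh D_n+O\Big(\sqrt\delta\;\frac{V_n+Y_n\log^2Y_n}{\sqrt n}\Big)+\sqrt N\,Y_n\,e_m .
\end{multline}
Let $N\to\infty$. The first term on the right tends a.s.\ to $c_\varphi D/(\sigma\sqrt{1-\delta})$. The third tends to zero in probability by Lemmas \ref{lem:refl} and \ref{lem:tight}. The second is $\sqrt\delta$ times a family which is tight uniformly in $\delta$ and $N$. Taking $\varphi=1$ and letting $\delta\to0$, we obtain \eqref{SH}.

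Now let $\varphi\in C^1(\R)$ have compact support. By \eqref{SH} and $D>0$, we have $\log Y_n/\sqrt m\to0$ in probability. Replace the argument of $\varphi$ in \eqref{final} with $-\log W_N(y)/(\sigma\sqrt N)$. This changes the left-hand side by at most $\sqrt N\,Y_N\,(C_\varphi\delta+o(1))$, where $o(1)$ tends to zero in probability. Letting $N\to\infty$ and then $\delta\to0$ gives
\[
\sqrt N\sum_yW_N(y)\,\varphi\Big(\frac{-\log W_N(y)}{\sigma\sqrt N}\Big)\longrightarrow\frac{c_\varphi}{\sigma}D\qquad\text{in probability.}
\]
Division by \eqref{SH} yields \eqref{rayleigh} for such $\varphi$. Both sides of \eqref{rayleigh} are integrals against probability measures, so the convergence extends to all bounded continuous functions.
\end{proof}

\section{Fixed points -- proof of Theorem \ref{thm:fix}}\label{sec:fix}

We compare two solutions driven by the same weights, as is customary for linear systems with finite mean. The conservation of the mean is of no use here. It is replaced by the fact that $Y_n$ decays too slowly to be summable.

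\begin{proof}[Proof of Theorem \ref{thm:fix}]
Formula \eqref{Deq} at arbitrary starting points and times reads $D^{(n)}=A_{n+1}D^{(n+1)}$. The field $D^{(n+1)}$ is independent of $A_{n+1}$ and has the same $\Gamma$-invariant law as $D^{(n)}$. This law is therefore a fixed point, and so are its scale mixtures.

{\sc Step 1.} Let $\nu$ be a $\Gamma$-invariant fixed point. For each $N$, take $U_N$ with law $\nu$ independent of $\F_N$, and put $U_n=A_{n+1}U_{n+1}$ for $n<N$. The laws of $(U_0,\dots,U_N,\omega_1,\dots,\omega_N)$ are consistent. Kolmogorov's theorem gives a stationary process $(U_n,\omega_{n+1})_{n\ge0}$ with a $\Gamma$-invariant law. It satisfies $U_n=A_{n+1}U_{n+1}$, and $(U_j,\omega_{j+1})_{j\ge n}$ is independent of $\F_n$.

For a rational $a>0$ consider the fields
\[
g_n=U_n\wedge aD^{(n)}-A_{n+1}\big(U_{n+1}\wedge aD^{(n+1)}\big)\ge0 .
\]
The field $g_n$ is independent of $\F_n$, and $\iota=\E[g_n(x)\wedge1]$ depends neither on $n$ nor on $x$. Put $B_n=\sum_xW_n(x)(g_n(x)\wedge1)$. Then $B_n\le Y_n$ and $\E[B_n/Y_n]=\iota$. The series $\sum_n\sum_xW_n(x)g_n(x)$ telescopes, so $\sum_nB_n\le aD<\infty$. Therefore
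\[
\iota=\frac1N\sum_{n=N+1}^{2N}\E\Big[\frac{B_n}{Y_n}\Big]\le\max_{N<n\le2N}\P\Big[Y_n<\frac1N\Big]+\E\Big[1\wedge\sum_{n>N}B_n\Big].
\]
The right-hand side tends to zero, by \eqref{SH} and $D>0$. So almost surely $g_n(x)=0$ for all $n$, $x$ and $a$.

{\sc Step 2.} Let $R_n(x)=U_n(x)/D^{(n)}(x)$. Suppose that $R_{n+1}$ took two different values on $\supp p(x,\cdot)$. A rational $a$ between them would give $g_n(x)>0$, which is impossible. Hence $R_n(x)=R_{n+1}(y)$ whenever $p(x,y)>0$. By iteration,
\[
R_0(x)=R_n(y)\qquad\text{whenever }p^n(x,y)>0 .
\]
Thus the field $R_0$ is a deterministic function of $R_n$, and so it is independent of $\F_n$. This holds for every $n$, so $R_0$ is independent of $D^{(0)}$. The field $R=R_0$ has the required properties.

If $p$ is irreducible and aperiodic, then for any $x,x'$ we have $p^n(x,x)\,p^n(x',x)>0$ for large $n$. In that case $R$ is constant in space.
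\end{proof}

\section{Approach to the critical point -- proof of Theorem \ref{thm:near}}\label{sec:near}

\begin{proof}[Proof of Theorem \ref{thm:near}]
Let $\beta_0\le\beta<\beta_c$ and $t=t_\beta=\chi-1$. The existence, uniqueness and asymptotics of $\chi$ were obtained in \eqref{tbeta}. Since $\kappa(1+t/2)<1$ and $\|\cdot\|_{1+t}\le\|\cdot\|_{1+t/2}$, Corollary \ref{cor}(2) shows that for every $\eta\in\Co$
\begin{equation}\label{vanish}
\sum_y\eta_m(y)^{1+t}\longrightarrow0\qquad\text{in probability as }m\to\infty .
\end{equation}

{\sc Step 1, moments.} The variable $Y_n-1$ is the sum of the terms $(W_{j-1}p)(y)(\xi_j(y)-1)$, $j\le n$. Listed in the order of time, they are martingale differences. The inequality of von Bahr and Esseen \cite{BE} states that $\E|\sum d_i|^s\le2\sum\E|d_i|^s$ for martingale differences $d_i$ and $1\le s\le2$. For $1<s<\chi$ it gives
\[
\E|Y_n-1|^s\le C_s\sum_{j\ge1}u_j(s-1)\le C_s\sum_{j\ge1}\kappa(s)^j<\infty .
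\]
On the other hand, $\alpha(\beta)<0$, so $Y_n=\E[Y|\F_n]$ by Lemma \ref{lem:alpha}. If $\E Y^\chi$ were finite, the variables $\sum_yW_n(y)^\chi\le Y_n^\chi$ would be uniformly integrable. By \eqref{vanish} their means would tend to zero, contrary to Corollary \ref{cor}(2).

{\sc Step 2.} Take $f(w)=(w-w^{1+t})/t$ and write $\Hc_t(\zeta)=\sum_xf(\zeta(x))$. Since $\kappa(1+t)=1$, Corollary \ref{cor}(2) gives
\begin{equation}\label{PhiHt}
|\Phi_m(\eta)-\Hc_t(\eta)|\le C|\eta|\qquad\text{for all }m\text{ and }|\eta|\le1 .
\end{equation}
By Corollary \ref{cor}(3), $z=\Q_x[(Z_k^\zeta)^t]$ satisfies $|\log z|\le Ct\ell$, where $\ell=\ell(\zeta,x)$. Therefore, if $\beta_0$ is close enough to $\beta_c$,
\[
\big|\Q_x[f'(Z^\zeta_k)]\big|=\Big|\frac{1-z}t-z\Big|\le(C\ell+1)\,e^{Ct\ell}\le Ce^{\ell/8}.
\]
So \eqref{hyp} holds with a constant $\eps$ which depends neither on $\beta$ nor on $m$.

By \eqref{vanish}, $\Hc_t(\eta_m)$ converges in probability to $t^{-1}\lim_m|\eta_m|$. Proposition \ref{prop:var}, \eqref{PhiHt} and the bound $\P[\tau<\infty]\le|\eta|$ now yield, for every $\delta>0$,
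\[
\P\Big[\big|t^{-1}\lim_m|\eta_m|-\Hc_t(\eta)\big|>\delta\Big]\le C_\delta\,(|\eta|\wedge1).
\]
Indeed, they give this when $|\eta|$ is smaller than a constant depending on $\delta$, and otherwise the bound is trivial.

{\sc Step 3.} Apply the last bound conditionally on $\F_k$ with $\eta=W_k$. Displaying the dependence on $\beta$, we get
\[
\P\Big[\Big|\frac{Y(\beta)}{t_\beta}-\Hc_{t_\beta}(W_k^\beta)\Big|>\delta\Big]\le C_\delta\,\E\big[Y_k(\beta)\wedge1\big].
\]
For fixed $k$ and $\beta\uparrow\beta_c$, we have $W_k^\beta\to W_k^{\beta_c}$ and $t_\beta\to0$. Hence $\Hc_{t_\beta}(W^\beta_k)\to D_k$ a.s., and
\[
\limsup_{\beta\uparrow\beta_c}\P\Big[\Big|\frac{Y(\beta)}{t_\beta}-D\Big|>3\delta\Big]\le C_\delta\,\E\big[Y_k(\beta_c)\wedge1\big]+\P\big[|D_k-D|>\delta\big].
\]
By Theorem \ref{thm:D} the right-hand side tends to zero as $k\to\infty$.
\end{proof}

\appendix
\section{List of symbols}
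\noindent
\begin{tabularx}{\textwidth}{cX}
$A_n$ & random matrix $p(x,y)\xi_n(y)$\\
$\alpha$, $\sigma^2$ & asymptotic mean and variance of $S_n$ per step\\
$b_\eta$ & bound for the defect, Proposition \ref{prop:key}\\
$\Co$ & cone of nonzero, nonnegative, finitely supported row vectors\\
$\chi=1+t_\beta$ & root of $\kappa(\chi)=1$ for $\beta<\beta_c$\\
$D_n$, $\wh D_n$, $D$ & $\Hc(W_n)$, \ $D_n+Y_n\log Y_n$, \ their common limit at $\beta_c$\\
$\Delta^\eta_n$, $\Delta(m,n)$ & defects caused by merging paths\\
$\eta_n$, $\Hc(\eta)$ & $\eta A_1\cdots A_n$, \ $-\sum_x\eta(x)\log\eta(x)$\\
$\ell(\eta,x)$ & $1+|\log\eta(x)|+\log(|\eta|/\eta(x))$\\
$\Q_x$, $X_n$ & size-biased measure and its spine\\
$S_n$, $u_n(t)$ & $\log Z(0,n)$, \ $\Q[e^{tS_n}]$\\
$W_n$, $Y_n$ & $\delta_oA_1\cdots A_n$ and its total mass\\
$Z(m,n)$, $Z_n^\eta$ & $(A_{m+1}\cdots A_n)(X_m,X_n)$, \ $\eta_n(X_n)$
\end{tabularx}

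\begin{thebibliography}{BDGM}

\bibitem[AS]{AS} E. A\"id\'ekon, Z. Shi. The Seneta--Heyde scaling for the branching random walk. \emph{Ann. Probab.} 42 (2014), 959--993.

\bibitem[ABM]{ABM} G. Alsmeyer, J. D. Biggins, M. Meiners. The functional equation of the smoothing transform. \emph{Ann. Probab.} 40 (2012), 2069--2105.

\bibitem[BE]{BE} B. von Bahr, C.-G. Esseen. Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$. \emph{Ann. Math. Statist.} 36 (1965), 299--303.

\bibitem[BK1]{BK1} J. D. Biggins, A. E. Kyprianou. Measure change in multitype branching. \emph{Adv. in Appl. Probab.} 36 (2004), 544--581.

\bibitem[BK2]{BK2} J. D. Biggins, A. E. Kyprianou. Fixed points of the smoothing transform: the boundary case. \emph{Electron. J. Probab.} 10 (2005), 609--631.

\bibitem[B]{B} M. Birkner. A condition for weak disorder for directed polymers in random environment. \emph{Electron. Commun. Probab.} 9 (2004), 22--25.

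\bibitem[BLM]{BLM} S. Boucheron, G. Lugosi, P. Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem[BM]{BM} P. Boutaud, P. Maillard. A revisited proof of the Seneta--Heyde norming for branching random walks under optimal assumptions. \emph{Electron. J. Probab.} 24 (2019), no. 99.

\bibitem[BDGM]{BDGM} D. Buraczewski, E. Damek, Y. Guivarc'h, S. Mentemeier. On multidimensional Mandelbrot cascades. \emph{J. Difference Equ. Appl.} 20 (2014), 1523--1567.

\bibitem[C]{C} F. Comets. \emph{Directed Polymers in Random Environments}. Lecture Notes in Math. 2175, Springer, 2017.

\bibitem[CSZ]{CSZ} C. Cosco, I. Seroussi, O. Zeitouni. Directed polymers on infinite graphs. \emph{Comm. Math. Phys.} 386 (2021), 395--432.

\bibitem[DG]{DG} Y. Derriennic, Y. Guivarc'h. Th\'eor\`eme de renouvellement pour les groupes non moyennables. \emph{C. R. Acad. Sci. Paris S\'er. A} 277 (1973), 613--615.

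\bibitem[DRSV]{DRSV} B. Duplantier, R. Rhodes, S. Sheffield, V. Vargas. Renormalization of critical Gaussian multiplicative chaos and KPZ relation. \emph{Comm. Math. Phys.} 330 (2014), 283--330.

\bibitem[DL]{DL} R. Durrett, T. M. Liggett. Fixed points of the smoothing transformation. \emph{Z. Wahrsch. Verw. Gebiete} 64 (1983), 275--301.

\bibitem[GMX]{GMX} I. Grama, S. Mentemeier, H. Xiao. Spinal decomposition, martingale convergence and the Seneta--Heyde scaling for matrix branching random walks. arXiv:2507.09737.

\bibitem[G]{G} Y. Guivarc'h. Sur une extension de la notion de loi semi-stable. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 26 (1990), 261--285.

\bibitem[HL]{HL} R. Holley, T. M. Liggett. Generalized potlatch and smoothing processes. \emph{Z. Wahrsch. Verw. Gebiete} 55 (1981), 165--195.

\bibitem[JL]{JL} S. Junk, H. Lacoin. Strong disorder and very strong disorder are equivalent for directed polymers. arXiv:2402.02562.

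\bibitem[KP]{KP} J.-P. Kahane, J. Peyri\`ere. Sur certaines martingales de Benoit Mandelbrot. \emph{Adv. Math.} 22 (1976), 131--145.

\bibitem[K]{K} H. Kesten. Full Banach mean values on countable groups. \emph{Math. Scand.} 7 (1959), 146--156.

\bibitem[KM]{KM} K. Kolesko, S. Mentemeier. Fixed points of the multivariate smoothing transform: the critical case. \emph{Electron. J. Probab.} 20 (2015), 1--24.

\bibitem[La]{La} H. Lacoin. The localization transition for the directed polymer in a random environment is smooth. arXiv:2505.13382.

\bibitem[Ly]{Ly} R. Lyons. A simple path to Biggins' martingale convergence for branching random walk. In \emph{Classical and Modern Branching Processes}, IMA Vol. Math. Appl. 84, Springer, 1997, 217--221.

\bibitem[M]{M} T. Madaule. First order transition for the branching random walk at the critical parameter. \emph{Stochastic Process. Appl.} 126 (2016), 470--502.

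\bibitem[W]{W} W. Woess. \emph{Random Walks on Infinite Graphs and Groups}. Cambridge University Press, 2000.

\end{thebibliography}

\end{document}
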